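\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PMP}{\mathrm{PMP}}
\newcommand{\FPMP}{\mathrm{FPMP}}
\DeclareMathOperator{\mul}{mul}
\DeclareMathOperator{\pr}{pr}

\title{Stability, amenability and arithmetic in measure-preserving systems}
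\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a countable group is amenable if and only if the affine theory of its probability measure-preserving systems is stable.
  In fact, every non-amenable group has a free mixing system whose measure algebra interprets the ring of integers.
  The basic example is the action of $\SL_n(\bZ)$ on the $n$-torus, which we show interprets the ring of integers without parameters, for every $n \geq 2$.
  We also construct a finitely generated group none of whose free systems, Bernoulli shifts included, is stable.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The probability measure-preserving actions of a countable group $\Gamma$, or \emph{$\Gamma$-systems}, are a principal source of examples for affine logic.
Their measure algebras are the models of an affine theory $\PMP_\Gamma$, whose extremal models are the ergodic systems \cite[\S28]{BIT}.
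Ben Yaacov and Ibarluc\'ia \cite{BI} developed stability theory in this logic, and showed that stability of an affine theory can be checked in its extremal models.
The purpose of this paper is to determine for which groups the theory $\PMP_\Gamma$ is stable.

Quantifier-free formulas are stable in every $\Gamma$-system, and the systems whose theories have been described are stable as a consequence of quantifier elimination.
This is the case for aperiodic transformations \cite{BBHU}, for hyperfinite systems \cite{Gir}, \cite[Example~4.9]{BI}, and for the existentially closed systems of free groups \cite{BHI} and, more generally, of approximately treeable groups \cite{GST}.
In \cite{BIT}, the full type spaces of $\PMP_\Gamma$ are presumed to be very complicated in general, but we know of no earlier example of an unstable system.
Our main result, Theorem~\ref{thm:Main}, asserts that the following are equivalent for a countably infinite group $\Gamma$:
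\begin{enumerate}
\item The group $\Gamma$ is amenable.
\item The theory $\PMP_\Gamma$ is affinely stable.
\item Every ergodic $\Gamma$-system is stable in continuous logic.
\item No affine formula has the independence property in a free mixing $\Gamma$-system.
\item No free mixing $\Gamma$-system interprets $(\bZ,+,\times)$.
\end{enumerate}
For finitely generated groups with solvable word problem, these conditions are also equivalent to the decidability of the theory of free $\Gamma$-systems.

The first two sections contain no logic.
In Section~\ref{sec:Equivariant} we show that a measurable self-map of $\bT^n$ which almost commutes with the generators of $\SL_n(\bZ)$ is close to multiplication by an integer.
In Section~\ref{sec:Multiplication} we show that $kl = k'l'$ exactly when the map $x \mapsto (kx,lx,k'x,l'x)$ lifts, almost equivariantly, to a certain fixed circle bundle.
The point is that the tolerance does not depend on the integers involved.

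Section~\ref{sec:Interpretation} turns these facts into an interpretation.
Theorem~\ref{thm:Torus} states that $\SL_n(\bZ) \curvearrowright \bT^n$ interprets $(\bZ,+,\times)$ without parameters, for every $n \geq 2$.
Consequently, its theory has the Turing degree of true arithmetic and admits no bound on quantifier complexity.
The closest earlier result that we know of is due to Li \cite{Li}, who interpreted arithmetic in the two-valued first-order theory of exact independence of random variables.
That interpretation is not available in continuous logic, in which probability algebras are stable.

In Section~\ref{sec:Amenability} we pass to arbitrary non-amenable groups.
We follow the route taken in orbit equivalence by Ioana \cite{Ioa} and Epstein \cite{Eps}, namely co-induction of a toral action, from a measurable free subgroup provided by Gaboriau and Lyons \cite{GL}.
Along the way we obtain the converse of \cite[Example~4.9]{BI}: for an ergodic invariant random subgroup $\theta$ of infinite index, the theory $\PMP_\theta$ is stable only if $\theta$ is hyperfinite (Corollary~\ref{cor:IRS}).

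Thus all the free systems of an amenable group are stable, while a non-abelian free group has both stable and unstable ones.
In Section~\ref{sec:Monster} we show that the remaining possibility also occurs: there is a finitely generated group with no stable free system.

\section{Approximately equivariant maps}
\label{sec:Equivariant}

Unless stated otherwise, systems act on standard probability spaces, whose measures are all denoted by $\mu$.
We write $\bT = \bR/\bZ$ and $e(t) = \exp(2\pi i t)$.
We equip $\bT^n$ with the Haar measure and with the invariant metric given by $|x|^2 = \sum_i |e(x_i) - 1|^2$.
For measurable maps $a,b$ into a compact metric space we let $d(a,b) = \int d\bigl(a(x),b(x)\bigr) \, d\mu(x)$.

For $i \neq j$, let $E_{ij} \in \SL_n(\bZ)$ be the matrix that adds the $j$th coordinate of a vector to its $i$th coordinate.
When $n = 2$ we write $\gamma_1 = E_{12}$ and $\gamma_2 = E_{21}$.
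The following is the familiar estimate behind the relative property (T) of $\bZ^2$ in $\SL_2(\bZ) \ltimes \bZ^2$; compare \cite{Bur,Sha}.

\begin{lem}
  \label{lem:Gap}
  \begin{enumerate}
  \item Let $\nu$ be a finite Borel measure on $\bR^2$ such that $|\nu(\gamma_i B) - \nu(B)| \leq \varepsilon_i$ for every Borel set $B$ and $i = 1,2$.
    Then $\nu(\bR^2 \setminus \{0\}) \leq 2(\varepsilon_1 + \varepsilon_2)$.
  \item Let $W$ be a strongly continuous unitary representation of $\bR^2$, and $P$ the projection onto its invariant vectors.
    Let $U_1,U_2$ be unitaries such that $U_i W(v) U_i^* = W(\gamma_i^{-1} v)$.
    Then for every vector $\xi$,
    \begin{gather*}
      \|\xi - P\xi\| \leq 4 \sum_{i=1,2} \|U_i \xi - \xi\|.
    \end{gather*}
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $B_+$ be the set of non-zero vectors with slope in $[0,\infty)$, and $B_-$ the set of the remaining non-zero vectors.
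  Then $B_\pm = \gamma_1^{\pm1} B_\pm \sqcup \gamma_2^{\pm1} B_\pm$.
  Hence $\nu(B_\pm) \geq 2\nu(B_\pm) - \varepsilon_1 - \varepsilon_2$, which gives (1).

  For (2), since $P$ commutes with each $U_i$, we may assume that $P\xi = 0$.
  The spectral measure $\nu$ of $\xi$ then gives mass $\|\xi\|^2$ to $\bR^2 \setminus \{0\}$.
  The spectral measure of $U_i \xi$ is the image of $\nu$ under the transpose of $\gamma_i$, which is $\gamma_{3-i}$.
  On every Borel set it differs from $\nu$ by at most $2\|\xi\| \|U_i \xi - \xi\|$, so we may apply (1).
\end{proof}

Fix $n \geq 2$, and let $F$ be the free group on $S = \{s_{ij} : i \neq j\} \cup \{t\}$.
Let $B = \{x \in \bT^n : x_1 \in [0,1/2)\}$.
We make $F$ act on $\bT^n$ by $s x = \alpha_s(x) x$, where
\begin{gather*}
  \alpha_{s_{ij}}(x) = E_{ij},
  \qquad
  \alpha_t(x) =
  \begin{cases}
    E_{21} & \text{if } x \in B, \\
    1 & \text{otherwise}.
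  \end{cases}
\end{gather*}
This action preserves the measure.
We shall need to consider its product with an $F$-system $Z$ over which we have no control.
The generator $t$ is there to rule out equivariant maps that come from $Z$.

\begin{dfn}
  Let $Z$ be an $F$-system.
  The \emph{defect} of a measurable map $a \colon Z \times \bT^n \to \bT^n$ is
  \begin{gather*}
    \delta(a) = \sum_{s \in S} \int \bigl| a(sz,sx) - \alpha_s(x) a(z,x) \bigr| \, d\mu(z) \, dx.
  \end{gather*}
  We denote by $\delta_0(a)$ the same sum with the term $s = t$ omitted.
  For a measurable function $k \colon Z \to \bZ$, and in particular for a constant one, we define
  \begin{gather*}
    [k](z,x) = k(z) x,
    \qquad
    \partial(k) = \sum_{s \in S} \mu\{z : k(sz) \neq k(z)\}.
  \end{gather*}
\end{dfn}

The defect is a Lipschitz function of $a$.
Multiplication by a non-zero integer preserves the Haar measure, so letting $c_n = \int |x| \, dx$, we have
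\begin{gather}
  \label{eq:Discrete}
  d\bigl([k],[l]\bigr) = c_n \, \mu\{k \neq l\},
  \qquad
  \delta\bigl([k]\bigr) = c_n \, \partial(k).
\end{gather}

The next proof uses the linearity test of Blum, Luby and Rubinfeld \cite{BLR}, analysed by Fourier expansion as in \cite{BCHKS}.

\begin{prp}
  \label{prp:Rigidity}
  Let $n \geq 3$, let $Z$ be an $F$-system, and assume that $\delta(a_m) \to 0$.
  Then there are $k_m \colon Z \to \bZ$ such that $d\bigl(a_m,[k_m]\bigr) \to 0$ and $\partial(k_m) \to 0$.
  If $Z$ is a single point, it is enough to assume that $\delta_0(a_m) \to 0$.
\end{prp}
\begin{proof}
  We drop the index $m$, write $\approx$ when a difference tends to zero in measure, and let $a_1,\dots,a_n$ be the coordinates of $a$.

  Let $f_i = e(a_i)$.
  If $i,j,l$ are distinct, then $f_i \circ s_{jl} \approx f_i \approx f_i \circ s_{lj}$.
  Apply Lemma~\ref{lem:Gap}(2) to the translations in the coordinates $(x_j,x_l)$: averaging over these two coordinates changes $f_i$ by $o(1)$ in $L^2$.
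  Since $n \geq 3$, every $j \neq i$ belongs to such a pair.
  Therefore $f_i \approx g_i(z,x_i)$, where $g_i = \bE[f_i \mid z,x_i]$ and $|g_i| \leq 1$.

  Let $j \neq i$ and $s = s_{ij}$.
  Since $f_i \circ s \approx f_i f_j$, we have
  \begin{align*}
    1 - o(1)
    & \leq \left| \int g_i(sz,x_i + x_j) \, \overline{g_i(z,x_i) g_j(z,x_j)} \, d\mu(z) \, dx \right| \\
    & \leq \int \sum_{k \in \bZ} \bigl| \hat g_i(sz,k) \, \hat g_i(z,k) \, \hat g_j(z,k) \bigr| \, d\mu(z)
      \leq \int \max_k |\hat g_i(z,k)| \, d\mu(z),
  \end{align*}
  using Cauchy--Schwarz and Parseval in the last step.
  Let $k_i(z)$ attain the maximum, and let $e(\tau_i(z))$ be the phase of the corresponding coefficient.
  Then $a_i \approx k_i(z) x_i + \tau_i(z)$.

  We substitute this in $a_i \circ s \approx a_i + a_j$.
  A non-trivial character of $\bT^n$ is uniformly distributed, and remains so after adding a constant.
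  Hence the coefficients of $x_i$ and of $x_j$ on both sides must agree, i.e., $k_i(z) = k_i(sz) = k_j(z)$, with probability tending to one.
  Letting $k = k_1$, we obtain
  \begin{gather}
    \label{eq:Tau}
    a \approx [k] + \tau(z),
    \qquad
    \tau_j \approx \tau_i \circ s_{ij} - \tau_i \quad (i \neq j).
  \end{gather}
  If $Z$ is a point, it follows that $\tau \approx 0$, and we have not used $t$.

  In general, $a_1 \circ t \approx a_1$ shows that $k(tz) = k(z)$ with probability tending to one.
  The relation $a_2 \circ t \approx a_2 + 1_B \, a_1$ then becomes $\tau_2(tz) - \tau_2(z) \approx 1_B(x) \tau_1(z)$.
  The left hand side does not depend on $x$, and $B$ has measure $1/2$, so $\tau_1 \approx 0$.
  By \eqref{eq:Tau}, $\tau \approx 0$.
  Finally, $\delta([k]) \to 0$, so $\partial(k) \to 0$ by \eqref{eq:Discrete}.
\end{proof}

When $n = 2$ the stabiliser of a coordinate is amenable, and the first step of this argument fails.
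Instead, we magnify $a$ at the scale at which it begins to oscillate.

\begin{prp}
  \label{prp:RigidityTwo}
  Let $a_m \colon \bT^2 \to \bT^2$ be measurable, and assume that $\delta_0(a_m) \to 0$.
  Then $\inf_{k \in \bZ} d\bigl(a_m,[k]\bigr) \to 0$.
\end{prp}
\begin{proof}
  It suffices to prove convergence along an arbitrary non-principal ultrafilter $\cU$.
  Write $\|b\|^2 = \int |b|^2$.
  Let $r(b)$ be the largest $r \in (0,1]$ such that $\|b(\cdot + v) - b\| \leq 1/4$ for all $v \in \bR^2$ of Euclidean length at most $r$.
  Subtracting $[k]$ does not change $\delta_0$, so we may assume that $r_m = r(a_m)$ satisfies
  \begin{gather}
    \label{eq:Scale}
    r\bigl(a_m - [k]\bigr) < 2 r_m \qquad \text{for all } k \in \bZ.
  \end{gather}

  Let $X$ be the ultrapower of $\bT^2$ along $\cU$, with the Loeb measure.
  By Lemma~\ref{lem:Gap}(2) applied to $L^2(\bT^2)$, the action of $\SL_2(\bZ)$ on $X$ is ergodic.
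  The limit $a \colon X \to \bT^2$ of the maps $a_m$ is equivariant.
  A bounded sequence $h = (h_m)$ in $\bR^2$ defines a measure-preserving map $T_h \colon (x_m) \mapsto (x_m + r_m h_m)$ of $X$, and $\gamma T_h \gamma^{-1} = T_{\gamma h}$.
  We identify $\bR^2$ with the constant sequences, and call $h$ \emph{null} if $\lim_\cU h_m = 0$.
  Let $\cA$ be the $\sigma$-algebra of sets that are invariant, up to measure zero, under each $T_h$ with $h$ null.
  It is preserved by $\SL_2(\bZ)$.

  \emph{Step 1: $a$ is $\cA$-measurable.}
  Let $\nu$ be any $\SL_2(\bZ)$-invariant probability measure on $\bT^2$, and let $O = (-1/4,1/4)^2$.
  Since $\gamma_i^{\pm1} O \subseteq (-1/2,1/2)^2$, the restriction of $\nu$ to $O$, viewed as a measure on $\bR^2$, satisfies the hypothesis of Lemma~\ref{lem:Gap}(1) with $\varepsilon_i = \nu(\bT^2 \setminus O)$.
  As $|y|^2 \geq 2$ outside $O$, we get
  \begin{gather}
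    \label{eq:Atom}
    \nu(\{0\}) \geq 1 - 5 \nu(\bT^2 \setminus O) \geq 1 - \frac{5}{2} \int |y|^2 \, d\nu(y).
  \end{gather}
  Write $a = (a^1,a^2)$ and $f = \bigl(e(a^1),e(a^2)\bigr)$.
  The projection $\bE[f \mid \cA]$ lies in the closed convex hull of $\{f \circ T_h : h \text{ null}\}$, so $\|f - \bE[f \mid \cA]\|_2 \leq 1/4$.
  Let $\eta_x$ be the conditional law of $a$ given $\cA$, so that $\eta_{\gamma x} = \gamma_* \eta_x$.
  Let $\nu$ be the law of the difference of two independent samples of $\eta_x$, for a random $x$.
  Then $\nu$ is invariant, and $\int |y|^2 \, d\nu = 2\|f - \bE[f \mid \cA]\|_2^2 \leq 1/8$.
  By \eqref{eq:Atom}, $\nu(\{0\}) > 1/2$, so with positive probability $\eta_x$ has an atom of mass greater than $1/2$.
  The invariant set $\bigl\{x : \eta_x(\{a(x)\}) > 1/2\bigr\}$ therefore has positive measure, and hence full measure.
  Such an atom is unique, so $a$ is $\cA$-measurable.

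  It follows that $v \mapsto a \circ T_v$ is continuous on $\bR^2$.
  Indeed, suppose that $v_j \to 0$ and $\|a \circ T_{v_j} - a\| > \varepsilon$.
  Let $h_m = v_j$ for the largest $j \leq m$ such that $\|a_m(\cdot + r_m v_j) - a_m\| > \varepsilon$, and $h_m = 0$ if there is none.
  Then $h$ is null and $a \circ T_h \neq a$, a contradiction.

  \emph{Step 2: there is $\lambda \in \bR$ such that $a \circ T_h = a + \lambda \lim_\cU h_m$ for every bounded $h$.}
  By Step 1 we may assume that $h = v \in \bR^2$.
  We use Mautner's argument.
  Since $a^1 \circ \gamma_2 = a^1$, the number $\|a^1 \circ T_v - a^1\|$ does not change when $v$ is replaced with $\gamma_2^j v$.
  Taking $v = (u/j,0)$ and letting $j \to \infty$, we see that $a^1$ is invariant under $T_{(0,u)}$ for every $u \in \bR$.
  By equivariance, $a^2$ is invariant under $T_{(u,0)}$, and $a^1 - a^2$ under $T_{(u,u)}$.
  We may therefore define
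  \begin{gather*}
    c_u = a^1 \circ T_{(u,u)} - a^1 = a^2 \circ T_{(u,u)} - a^2,
  \end{gather*}
  and then $a \circ T_v - a = (c_{v_1},c_{v_2})$.
  In the identity $(a \circ T_{\gamma v} - a) \circ \gamma = \gamma (a \circ T_v - a)$, consider the first coordinate for $\gamma = \gamma_2$ and the second for $\gamma = \gamma_1$.
  They show that each $c_u$ is invariant, and hence constant.
  Thus $u \mapsto c_u$ is a continuous homomorphism $\bR \to \bT$, i.e., $c_u = \lambda u$.

  \emph{Step 3: conclusion.}
  There are integers $k_m$ such that $\lim_\cU k_m r_m = \lambda$.
  This is clear if $\lim_\cU r_m = 0$.
  If $\lim_\cU r_m = r > 0$, then Step 2 with $h_m = (1/r_m,0)$ for $\cU$-almost all $m$ shows that $\lambda/r \in \bZ$, and we take $k_m = \lambda/r$.
  Let $b_m = a_m - [k_m]$.
  Since Step 2 holds for all bounded sequences,
  \begin{gather*}
    \lim_\cU \ \sup \bigl\{ \|b_m(\cdot + v) - b_m\| : v \in \bR^2 \text{ of length at most } 2r_m \bigr\} = 0.
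  \end{gather*}
  Hence $r(b_m) \geq \min(1,2r_m)$ for $\cU$-almost all $m$, and \eqref{eq:Scale} forces $2r_m > 1$.
  The supremum therefore ranges over all translations of $\bT^2$, so $b_m$ converges along $\cU$ to a constant.
  This constant is fixed by $\gamma_1$ and $\gamma_2$, so it is zero.
\end{proof}

\section{Multiplication as a lifting problem}
\label{sec:Multiplication}

The product of two integers corresponds to the composition of two maps, which is not an operation of the measure algebra.
We use instead the classical fact that pulling back the Poincar\'e bundle along $x \mapsto (kx,lx)$ yields a circle bundle that depends only on $kl$.

Let $\omega(u,v) = u_1 v_2 - u_2 v_1$.
Notice that $\omega(p,v) \in \bT$ makes sense for $p \in \bZ^2$ and $v \in \bT^2$.
Let $N$ be the quotient of $\bR^2 \times \bT^2 \times \bR^2 \times \bT^2 \times \bT$ by the identifications
\begin{gather*}
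  (u,v,u',v',\vartheta) \sim \bigl(u + p, v, u' + p', v', \vartheta + \omega(p,v) - \omega(p',v')\bigr),
  \qquad p,p' \in \bZ^2.
\end{gather*}
This is a compact principal $\bT$-bundle $\pr \colon N \to (\bT^2)^4$, on which we fix a compatible metric.
The group $\SL_2(\bZ)$ preserves $\omega$, so it acts on $N$ through the first four coordinates, commuting with $\bT$.

\begin{dfn}
  Let $n \geq 2$, let $Z$ be an $F$-system, and write $s_1 = s_{12}$ and $s_2 = s_{21}$.
  Given $a,b,a',b' \colon Z \times \bT^n \to \bT^n$, let $q \colon Z \times \bT^n \to (\bT^2)^4$ consist of the first two coordinates of each of them.
  We define
  \begin{gather*}
    \mul(a,b,a',b') = \inf_{f \colon Z \times \bT^n \to N} \Bigl( d(\pr \circ f, q) + \sum_{i=1,2} d(f \circ s_i, \gamma_i f) \Bigr).
  \end{gather*}
\end{dfn}

This is a Lipschitz function of its four arguments.
In order to bound it from below we need a spectral gap for twisted representations.
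When $Z$ is a point, such a gap is known from the work of Bekka and Heu \cite{BH} on Heisenberg nilmanifolds.
We give a direct proof of the form that we need.

For an integer $\Delta$, let $H_\Delta$ be the Hilbert space of measurable functions $\xi \colon Z \times \bR^2 \to \bC$ that are square-integrable on $Z \times [0,1]^2$ and satisfy
\begin{gather*}
  \xi(z,u + p) = e\bigl(\Delta \omega(p,u)\bigr) \xi(z,u) \qquad \text{for } p \in \bZ^2.
\end{gather*}
The formula $U_i \xi(z,u) = \xi(s_i z, \gamma_i u)$ defines a unitary operator on $H_\Delta$.

\begin{lem}
  \label{lem:TwistedGap}
  If $\Delta \neq 0$ and $\xi \in H_\Delta$, then $\|\xi\|^2 \leq 128 \sum_i \|U_i \xi - \xi\|^2$.
\end{lem}
\begin{proof}
  For $v \in \bR^2$ let $W(v) \xi(z,u) = e\bigl(\Delta \omega(v,u)\bigr) \xi(z,u + v)$.
  These are unitaries of $H_\Delta$, strongly continuous in $v$, and direct computation gives
  \begin{gather*}
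    W(v) W(v') = e\bigl(\Delta \omega(v',v)\bigr) W(v + v'),
    \qquad
    U_i W(v) U_i^* = W(\gamma_i^{-1} v).
  \end{gather*}
  Conjugation by $W$ is therefore a representation of $\bR^2$ on the Hilbert--Schmidt operators of $H_\Delta$.
  It has no non-zero invariant vector $T$.
  For otherwise an eigenspace of $T^* T$, of some finite dimension $j \geq 1$, would be invariant under $W$.
  Taking determinants, we would get $e\bigl(2j\Delta \omega(v',v)\bigr) = 1$ for all $v,v'$, which is absurd.

  We may assume that $\|\xi\| = 1$.
  The projection $T$ onto $\bC\xi$ has Hilbert--Schmidt norm one, and $\|U_i T U_i^* - T\|_{\mathrm{HS}} \leq 2\|U_i \xi - \xi\|$.
  By Lemma~\ref{lem:Gap}(2), $1 \leq 8 \sum_i \|U_i \xi - \xi\|$, and the assertion follows.
\end{proof}

\begin{prp}
  \label{prp:Multiplication}
  Let $n \geq 2$ and let $Z$ be an $F$-system.
  \begin{enumerate}
  \item If $k,l,k',l' \in \bZ$ and $kl = k'l'$, then $\mul\bigl([k],[l],[k'],[l']\bigr) = 0$.
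  \item Let $k_m,l_m,k'_m,l'_m \colon Z \to \bZ$ be four sequences along which $\partial$ tends to zero.
    If $\mul\bigl([k_m],[l_m],[k'_m],[l'_m]\bigr) \to 0$, then $\mu\{k_m l_m \neq k'_m l'_m\} \to 0$.
  \end{enumerate}
\end{prp}
\begin{proof}
  Only $s_1$ and $s_2$ are involved, so we may absorb the last $n - 2$ coordinates into $Z$ and assume that $n = 2$.
  Given $k,l,k',l' \colon Z \to \bZ$, let $\Delta = kl - k'l'$.
  For $u \in \bR^2$, let $\sigma(z,u) \in N$ be the class of $(ku,lu,k'u,l'u,0)$, the four functions being evaluated at $z$.
  Writing the action of $\bT$ additively, we have
  \begin{gather}
    \label{eq:Section}
    \sigma(z,u + p) = \sigma(z,u) - \Delta(z) \omega(p,u) \qquad \text{for } p \in \bZ^2.
  \end{gather}
  Moreover, $\sigma(s_i z,\gamma_i u) = \gamma_i \sigma(z,u)$ whenever $z$ belongs to the set $Z_i$ on which the four functions take the same values at $z$ and at $s_i z$.
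  In the situation of (1), $\sigma$ thus descends to an equivariant lift of $q$, and we are done.

  For (2), drop the index $m$ again, and choose $f$ almost attaining the infimum.
  Since $\pr$ is an open map between compact spaces, a point whose projection is close to $y$ is close to the fibre over $y$, uniformly.
  We may therefore assume that $\pr \circ f = q$.
  Then $f(z,u + \bZ^2) = \sigma(z,u) + \vartheta(z,u)$ for a measurable $\vartheta \colon Z \times \bR^2 \to \bT$.
  By \eqref{eq:Section}, for each integer $j$ the function $\xi_j = 1_{\{\Delta = j\}} \, e(\vartheta)$ belongs to $H_j$.

  For $z \in Z_i$, the points $f(s_i z,\gamma_i u)$ and $\gamma_i f(z,u)$ lie in the same fibre, and differ by $\vartheta(s_i z,\gamma_i u) - \vartheta(z,u)$.
  Since $\bT$ acts freely on the compact space $N$, this difference tends to zero in measure on $Z_i \times [0,1]^2$.
  Outside $Z_i$, the function $\sum_j |U_i \xi_j - \xi_j|^2$ is bounded by $4$, and $\mu(Z_i) \to 1$.
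  By Lemma~\ref{lem:TwistedGap},
  \begin{gather*}
    \mu\{\Delta \neq 0\} = \sum_{j \neq 0} \|\xi_j\|^2 \leq 128 \sum_{i=1,2} \sum_{j \neq 0} \|U_i \xi_j - \xi_j\|^2 \to 0.
    \qedhere
  \end{gather*}
\end{proof}

\section{Interpreting the integers}
\label{sec:Interpretation}

To a $\Gamma$-system $X$ one associates the metric structure $M_X$ consisting of its measure algebra, with the Boolean operations, the measure, and a function symbol for each element of $\Gamma$ (see \cite{IT} or \cite[\S28]{BIT}).
Model-theoretic properties of $X$ are by definition those of $M_X$.
Affine formulas are built from atomic ones using affine combinations, $\sup$ and $\inf$.
Their uniform limits, possibly in countably many variables, are the affine definable predicates.

Let us recall how to speak of maps from $X$ to a compact metric space $K$.
Fix a continuous surjection $2^\bN \to K$, using binary expansions when $K$ is a torus.
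A countable tuple in $M_X$ is a measurable map $X \to 2^\bN$, so it codes a map $X \to K$.
Since the surjection has a Borel section, every measurable map has a code.
If $h$ is a continuous function on a product of such spaces and $g_1,\dots,g_r \in \Gamma$, then
\begin{gather}
  \label{eq:Predicate}
  \int_C h(a_1 \circ g_1, \dots, a_r \circ g_r) \, d\mu
\end{gather}
is an affine definable predicate in the set $C$ and the codes of the $a_i$, as one sees by approximating $h$ with locally constant functions of the codes.
In particular, the maps $X \to K$ form an imaginary sort, over which we may quantify.

The \emph{full group} of $X$ consists of the automorphisms of $(X,\mu)$ that agree with an element of $\Gamma$ on each piece of some countable partition.
If the $g_i$ belong to the full group, then \eqref{eq:Predicate} is still an affine definable predicate, with the pieces as parameters: it splits as a uniformly convergent series of terms of the previous kind.

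\begin{dfn}
  Let $M$ be a metric structure.
  \begin{itemize}
  \item A formula $\varphi(x,y)$ has the \emph{independence property} in $M$ if there are $r < r'$ such that for every finite set $I$ there exist $(a_i : i \in I)$ and $(b_J : J \subseteq I)$ with $\varphi(a_i,b_J) \leq r$ for $i \in J$, and $\varphi(a_i,b_J) \geq r'$ for $i \notin J$.
  \item We say that $M$ \emph{interprets} $(\bZ,+,\times)$ if, after naming countably many parameters, there is a definable set $D$ in an imaginary sort, and a bijection $\bZ \to D$ under which the indicator functions of equality and of the graphs of $+$ and $\times$ are restrictions of definable predicates.
  \end{itemize}
\end{dfn}

By compactness, a formula with the independence property in $M$ is unstable in every theory that $M$ satisfies.
In an interpretation, since one may quantify over $D$, every relation definable in the ring is given by a definable predicate.
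In particular this holds for the order, so $M$ is unstable.
We shall use the usual criterion for definability \cite[Prop.~9.19]{BBHU}: the zero set $D$ of a definable predicate $\delta \geq 0$ is definable as soon as $\delta(a_m) \to 0$ implies $d(a_m,D) \to 0$.

\begin{thm}
  \label{thm:Torus}
  For every $n \geq 2$, the system $\SL_n(\bZ) \curvearrowright \bT^n$ interprets $(\bZ,+,\times)$, without parameters.
\end{thm}
\begin{proof}
  Take $Z$ to be a point.
  The predicates $\delta_0$ and $\mul$ are definable without parameters.
  By Propositions~\ref{prp:Rigidity} and \ref{prp:RigidityTwo}, $D = \{[k] : k \in \bZ\}$ is the zero set of $\delta_0$, and is definable.
  On $D$, the predicates
  \begin{gather}
    \label{eq:ThreePredicates}
    d(a,b), \qquad d(a + b,c), \qquad \mul(a,b,a',b')
  \end{gather}
  vanish on the relations $k = l$, $k + l = j$ and $kl = k'l'$, respectively.
  By \eqref{eq:Discrete} and Proposition~\ref{prp:Multiplication}, they are bounded away from zero elsewhere.
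  Rescaling and truncating, we obtain the indicator functions of these relations.

  Using $[1]$ as a parameter we could now define multiplication.
  To avoid it, observe that $\{\pm1\}$ is the set of $u$ such that $\forall k,l \, \exists j \, (kl = uj)$.
  Represent the integer $uk$ by the pair $(u,k) \in \{\pm1\} \times \bZ$, up to a simultaneous change of sign.
  On pairs with the same first coordinate, $(u,j)$ represents the sum of $(u,k)$ and $(u,l)$ if and only if $k + l = j$, and their product if and only if $kl = uj$.
\end{proof}

From now on, $F$ is the free group of Section~\ref{sec:Equivariant} for $n = 3$.
Recall that an $F$-system is \emph{strongly ergodic} if $\mu(A_m)\bigl(1 - \mu(A_m)\bigr) \to 0$ whenever $\mu(sA_m \mathbin{\triangle} A_m) \to 0$ for all $s \in S$.

\begin{prp}
  \label{prp:Transfer}
  Let $X$ be a $\Gamma$-system on which $F$ acts by elements of the full group.
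  Assume that some $F$-invariant set $X_1$ of positive measure, with the normalised measure, is isomorphic as an $F$-system to a product $Z \times \bT^3$.
  \begin{enumerate}
  \item Some affine formula has the independence property in $X$.
  \item If $Z$ is strongly ergodic, then $X$ interprets $(\bZ,+,\times)$.
  \end{enumerate}
\end{prp}
\begin{proof}
  Name the sets $X_1$ and $Z \times B$, a code for $[1]$, and the pieces of the generators of $F$.
  Then $\delta$ and $\mul$ are affine definable predicates on maps $X_1 \to \bT^3$, and so is
  \begin{gather*}
    \psi(a,c) = \inf_b \, \bigl( \delta(b) + \mul(a,b,[1],c) \bigr).
  \end{gather*}
  If $k$ divides $j$, then $\psi([k],[j]) = 0$.
  Conversely, suppose that $\psi([k_m],[j_m]) \to 0$ for integers $k_m$ and $j_m$.
  By Proposition~\ref{prp:Rigidity}, we may take the witnesses to be of the form $[l_m]$, with $\partial(l_m) \to 0$.
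  By Proposition~\ref{prp:Multiplication}, $\mu\{k_m l_m = j_m\} \to 1$, so $k_m$ divides $j_m$ for large $m$.
  Hence there is $\varepsilon > 0$ such that $\psi([k],[j]) \geq \varepsilon$ whenever $k$ does not divide $j$.
  Approximate $\psi$ within $\varepsilon/3$ by an affine formula, and absorb its finitely many parameters into the second tuple of variables.
  The primes and their finite products witness (1).

  For (2), suppose that $\partial(k_m) \to 0$, and let $0 < \varepsilon < 1/3$.
  If no value of $k_m$ has probability greater than $1 - \varepsilon$, then some set of values has probability in $[\varepsilon,1 - \varepsilon]$.
  Each generator moves the preimage of this set by at most $\partial(k_m)$, so by strong ergodicity this happens for only finitely many $m$.
  Together with Proposition~\ref{prp:Rigidity}, this shows that $D = \{[k] : k \in \bZ\}$ is the zero set of $\delta$, and is definable.
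  We conclude using \eqref{eq:ThreePredicates} as before.
\end{proof}

Call a theory $T$ \emph{decidable} if the real number $\sup \{\sigma^M : M \vDash T\}$ is computable uniformly in the continuous sentence $\sigma$, built with the usual countable family of connectives.

\begin{cor}
  \label{cor:Undecidable}
  A theory that has a model interpreting $(\bZ,+,\times)$ is undecidable.

  For $n \geq 2$, the theory of $\SL_n(\bZ) \curvearrowright \bT^n$ is Turing equivalent to true arithmetic.
  Moreover, there is no $q$ such that every formula is, in this theory, a uniform limit of prenex formulas with at most $q$ blocks of quantifiers.
\end{cor}
\begin{proof}
  View $=$, $+$ and $\times$ as relation symbols.
  Let $M$ interpret the ring on $D$.
  By uniform continuity, approximation and truncation, there are $[0,1]$-valued formulas $U$, $R_=$, $R_+$, $R_\times$, with a finite tuple of parameters $p$, with the following properties.
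  The formula $U$ equals $1$ on $D$ and vanishes outside a small neighbourhood of $D$.
  On this neighbourhood, each $R$ returns the truth value of its relation at the nearest points of $D$.

  Translate a ring sentence $\chi$ to $\chi^*(p)$ by replacing its atomic formulas with the formulas $R$, negation with $1 - \cdot$, conjunction with $\min$, and $\exists x$ with $\sup_x \min(U(x),\cdot)$.
  In $M$, with the given parameters, $\chi^*$ is the truth value of $\chi$.
  In an arbitrary structure, with arbitrary $p$, the conditions $U > 1/2$ and $R > 1/2$ define a classical structure.
  By induction on formulas, $\chi$ holds in it if $\chi^* > 1/2$, and fails if $\chi^* < 1/2$.

  Let $Q$ be the conjunction of the equality axioms and of Robinson's arithmetic, relativised to the sums of four squares.
  The sentence $\sup_p (Q \wedge \chi)^*$ has value $1$ in $M$ if $Q \vdash \chi$, and value at most $1/2$ in every structure if $Q \vdash \neg\chi$.
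  These two sets of sentences $\chi$ are recursively inseparable, which proves the first assertion.

  For the torus no parameters are needed, so its theory computes true arithmetic.
  On the other hand, the finite unions of rational polytopes form a dense, invariant subalgebra, on which the operations and the measure are computable.
  On this subalgebra, the values of formulas with $q$ blocks of quantifiers are therefore uniformly computable from $0^{(q+1)}$.
  This gives the converse reduction.
  Finally, the binary digits of $[k]$ lie in this subalgebra and are computable from $k$.
  A bound $q$ as in the statement would thus make every arithmetical set computable from $0^{(q+1)}$, which is false.
\end{proof}

\section{Stability and amenability}
\label{sec:Amenability}

We rely on three results from measured group theory.

\begin{fct}
  \label{fct:MGT}
  Let $\Gamma$ be a countable group.
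  \begin{enumerate}
  \item \textup{(Gaboriau--Lyons \cite{GL})}
    If $\Gamma$ is non-amenable, then the free group of rank two acts freely on the Bernoulli shift $[0,1]^\Gamma$ by elements of the full group.
  \item \textup{(Bowen--Hoff--Ioana \cite{BoHI})}
    If $Y$ is an ergodic $\Gamma$-system whose orbit equivalence relation is not hyperfinite, then the same holds for its Bernoulli extension $\bigl\{(y,\beta) : y \in Y, \ \beta \in [0,1]^{\Gamma y}\bigr\}$, on which $\Gamma$ acts by $\gamma(y,\beta) = (\gamma y,\beta)$.
  \item \textup{(Chifan--Ioana \cite{CI})}
    Every subrelation of the orbit equivalence relation of $[0,1]^\Gamma$ admits a countable partition into invariant sets, on each of which it is either hyperfinite or strongly ergodic.
  \end{enumerate}
\end{fct}

In (1) and (2) we may of course replace two with any finite rank, by passing to a subgroup.

Let us recall Epstein's co-induction \cite{Eps,IKT}, in the case that we need.
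Let $Z$ be a $\Gamma$-system, and let $(w,z) \mapsto w * z$ be a free action of $F$ by elements of its full group.
Let $X$ be the set of pairs $(z,\zeta)$, where $z \in Z$ and $\zeta \colon \Gamma z \to \bT^3$ satisfies $\zeta(w * y) = w \zeta(y)$.
We choose $z$ according to $\mu$ and then, given $z$, choose the restrictions of $\zeta$ to the various $F$-orbits independently, so that each $\zeta(y)$ is uniformly distributed.
The conditional law of $\zeta$ only depends on the orbit $\Gamma z$.
Therefore $\gamma(z,\zeta) = (\gamma z,\zeta)$ makes $X$ into a $\Gamma$-system, which extends $Z$ and has the same stabilisers.

The group $F$ acts on $X$ by $w(z,\zeta) = (w * z,\zeta)$, through the full group.
Let $Z'$ be the $F$-system obtained from $X$ by forgetting the restriction of $\zeta$ to $F * z$.
That restriction is determined by $\zeta(z)$, so
\begin{gather}
  \label{eq:Splitting}
  X \cong Z' \times \bT^3 \qquad \text{as $F$-systems}.
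\end{gather}

\begin{thm}
  \label{thm:Extension}
  Every ergodic $\Gamma$-system that is not hyperfinite admits an extension with the same stabilisers, in which some affine formula has the independence property.
\end{thm}
\begin{proof}
  Co-induce over the Bernoulli extension, using Fact~\ref{fct:MGT}(2).
  Then apply Proposition~\ref{prp:Transfer}(1) to \eqref{eq:Splitting}.
\end{proof}

For an invariant random subgroup $\theta$ of $\Gamma$, let $\PMP_\theta$ be the affine theory of the systems whose stabilisers have law $\theta$ (see \cite[\S28]{BIT}).
Whether such a system is hyperfinite depends only on $\theta$ (see \cite{Gir}), and when it is, $\theta$ is called hyperfinite.
The theory of free systems is denoted $\FPMP_\Gamma$.

\begin{cor}
  \label{cor:IRS}
  Let $\theta$ be an ergodic invariant random subgroup, almost surely of infinite index.
  Then $\PMP_\theta$ is affinely stable if and only if $\theta$ is hyperfinite.
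\end{cor}
\begin{proof}
  If $\theta$ is hyperfinite, then $\PMP_\theta$ is stable, even in continuous logic \cite{Gir}, \cite[Example~4.9]{BI}.
  For the converse, some system has stabilisers of law $\theta$ \cite{AGV}.
  As $\theta$ is ergodic, so does almost every ergodic component of that system, and Theorem~\ref{thm:Extension} applies.
\end{proof}

In order to obtain an interpretation, we need $Z'$ to be strongly ergodic on some invariant set.
This might fail if distinct $F$-orbits run parallel to one another inside a $\Gamma$-orbit.
We prevent it by perturbing the action at random.

\begin{lem}
  \label{lem:Random}
  Let $\Gamma$ be non-amenable.
  Then there exist a free action $*$ of $F$ on the Bernoulli shift $Z \cong [0,1]^\Gamma$ by elements of the full group, and constants $C$ and $\kappa < 1$, such that:
  \begin{enumerate}
  \item $\mu\{z : \gamma z \in F * z\} \to 0$ as $\gamma \to \infty$ in $\Gamma$.
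  \item Let $(w_m)$ be the simple random walk on $F$, independent of $z$.
    Then for all $g,g' \in \Gamma$ and all $m$,
    \begin{gather*}
      \bP\bigl( gz \notin F * z \ \text{ and } \ g'(w_m * z) \in F * (gz) \bigr) \leq C \kappa^m.
    \end{gather*}
  \end{enumerate}
\end{lem}
\begin{proof}
  Enumerate the generators of $F$ as $s_1,\dots,s_r$.
  Let $F^+$ be the free group on these and on new letters $u_1,\dots,u_r$, and let $v \mapsto \bar v$ be the retraction $F^+ \to F$ that kills the $u_i$.
  By Fact~\ref{fct:MGT}(1), $F^+$ acts freely on $Z_0 = [0,1]^\Gamma$ through the full group.
  For each $i$, measurably partition almost every $u_i$-orbit into sets of three points \cite[Prop.~7.4]{KM}, which we call \emph{$i$-blocks}.

  Let $Z = Z_0 \times ([0,1]^r)^\Gamma$.
  The projection $z \mapsto z_0$ is bijective on orbits, so we identify $\Gamma z$ with $\Gamma z_0$, and lift the blocks and the action of $F^+$.
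  Each point of the orbit carries $r$ additional labels.
  On each $i$-block, let $\pi_i$ be the permutation that takes the order induced by a fixed Borel linear order of $Z_0$ to the order of the $i$th labels.
  Then $\pi_i$ belongs to the full group of $Z$.
  Given $z_0$, the permutations of the various blocks are independent and uniform.
  We define
  \begin{gather*}
    s_i * y = s_i \pi_i(y).
  \end{gather*}

  Let $w \in F$ be a reduced word.
  Then $w * y = vy$, where $v \in F^+$ is obtained from $w$ by replacing each letter $s_i^{\pm1}$ with some $(s_i u_i^j)^{\pm1}$.
  Since $\bar v = w$, the action $*$ is free.
  We make two further observations.

  First, for each letter $s_i^{\pm1}$, the computation of $w * y$ uses one value $\pi_i(p)$, at a point $p \in F * y$, and these values belong to distinct blocks.
  Indeed, assign to each point $v'y$, with $v' \in F^+$, the position $\bar v' \in F$.
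  Positions are constant on blocks.
  A step between the positions $h$ and $s_i h$, in either direction, uses an $i$-block in position $h$, and a reduced path crosses no edge twice.

  Second, no letter $s_i^{\pm1}$ cancels in the expression for $v$, and any two adjacent powers of letters $u_i$ have distinct indices.
  Hence $v$ determines both $w$ and the exponents $j$.
  In other words, given $z_0$, the points $y$ and $y'$ determine the only path by which $y'$ can belong to $F * y$.

  Let $\ell(y,y')$ be the length of this path if it is possible for some choice of the permutations, and $\infty$ otherwise.
  It depends only on $z_0$, and at most $(6r + 1)^R$ points $y'$ satisfy $\ell(y,y') \leq R$.
  By our observations, the event $y' \in F * y$ prescribes one value in each of $\ell(y,y')$ distinct blocks.
  Therefore, for every $R$,
  \begin{gather*}
    \mu\{\gamma z \in F * z\} \leq 3^{-R} + \mu\{\ell(z,\gamma z) \leq R\}.
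  \end{gather*}
  The last term is summable over $\gamma$, which proves (1).

  For (2), condition on $z_0$, on $w_m$, and on the values used in computing $w_m * z$ along the reduced word.
  This determines $y = gz$ and $y' = g'(w_m * z)$.
  It reveals at most one value in each block, always at a point of $F * z$, and leaves the blocks independent.
  The event in question prescribes values in $\ell(y,y')$ distinct blocks, at points of $F * y$.
  It is impossible if the value at one of these points has been revealed, since it requires $F * y \neq F * z$.
  Its conditional probability is thus at most $2^{-\ell(y,y')}$.

  By Kesten's theorem, there is $\rho < 1$ such that $\bP(w_m = w) \leq \rho^m$ for all $w$.
  For fixed $z$ the map $w \mapsto g'(w * z)$ is injective, so $\bP\bigl(\ell(y,y') \leq R\bigr) \leq (6r + 1)^R \rho^m$.
  The probability in (2) is therefore at most $2^{-R} + (6r + 1)^R \rho^m$.
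  It remains to take $R = \lfloor cm \rfloor$, where $c > 0$ satisfies $(6r + 1)^c \rho < 1$.
\end{proof}

\begin{thm}
  \label{thm:NonAmenable}
  Every countable non-amenable group admits a free mixing system that interprets $(\bZ,+,\times)$, and in which some affine formula has the independence property.
\end{thm}
\begin{proof}
  Let $Z$ and $*$ be as in Lemma~\ref{lem:Random}, and let $X$ be the co-induced system.
  It is free, since $Z$ is.
  Call a bounded function on $X$ \emph{local} if it depends only on $z$ and on the values $\zeta(gz)$, for $g$ in some finite set $A \subseteq \Gamma$.
  Local functions are dense in $L^2(X)$.

  Mixing is checked as in \cite{IKT}.
  If $f$ and $f'$ are local, then given $z$, the functions $f \circ \gamma$ and $f'$ are independent unless $g\gamma z \in F * (g'z)$ for some $g,g' \in A$.
  By Lemma~\ref{lem:Random}(1), the probability of this exception tends to zero as $\gamma \to \infty$.
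  We may therefore replace $f$ and $f'$ with their conditional expectations on $Z$, which is mixing.

  Next, let $P$ be the Markov operator of the simple random walk of $F$, acting on $L^2(Z') \ominus L^2(Z)$.
  This space has a dense subset consisting of bounded functions $f$, with $\bE[f \mid z] = 0$, that depend only on $z$ and on those $\zeta(gz)$ for which $g \in A$ and $gz \notin F * z$, for some finite $A$.
  Given $z$ and $w_m$, the functions $f$ and $f \circ w_m$ are independent unless the event of Lemma~\ref{lem:Random}(2) occurs for some $g,g' \in A$.
  Thus
  \begin{gather*}
    |\langle P^m f, f \rangle| \leq C |A|^2 \|f\|_\infty^2 \kappa^m.
  \end{gather*}
  It follows that the spectral measure of $f$, for the self-adjoint operator $P$, is supported in $[-\kappa,\kappa]$.
  By density, $\|P\| \leq \kappa < 1$.
  Consequently, every asymptotically $F$-invariant sequence of subsets of $Z'$ is asymptotically $Z$-measurable.

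  A free measure-preserving action of $F$ is not hyperfinite on any invariant set of positive measure.
  By Fact~\ref{fct:MGT}(3), $F$ is therefore strongly ergodic on some invariant set $Z_1 \subseteq Z$ of positive measure.
  By the previous paragraph, it is strongly ergodic on the preimage of $Z_1$ in $Z'$.
  We conclude by \eqref{eq:Splitting} and Proposition~\ref{prp:Transfer}.
\end{proof}

\begin{thm}
  \label{thm:Main}
  The following are equivalent for a countably infinite group $\Gamma$:
  \begin{enumerate}
  \item The group $\Gamma$ is amenable.
  \item The theory $\PMP_\Gamma$ is affinely stable.
  \item Every ergodic $\Gamma$-system is stable in continuous logic.
  \item No affine formula has the independence property in a free mixing $\Gamma$-system.
  \item No free mixing $\Gamma$-system interprets $(\bZ,+,\times)$.
  \end{enumerate}
  If $\Gamma$ is finitely generated and has solvable word problem, then they are further equivalent to:
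  \begin{enumerate}
    \setcounter{enumi}{5}
  \item The theory $\FPMP_\Gamma$ is decidable.
  \end{enumerate}
\end{thm}
\begin{proof}
  (1) $\Longrightarrow$ (3).
  An ergodic system is either finite, and hence stable, or has stabilisers of infinite index.
  In the latter case it is hyperfinite by Ornstein--Weiss \cite{OW}, and hence stable by \cite{Gir}, \cite[Example~4.9]{BI}.

  (3) $\Longrightarrow$ (2).
  An extremal model of $\PMP_\Gamma$ is ergodic \cite[\S28]{BIT}, and so are its separable elementary substructures.
  By \cite[Thm.~4.3]{BI}, an affine formula that is stable in all the extremal models of a theory is stable in that theory.

  (2) $\Longrightarrow$ (4) and (3) $\Longrightarrow$ (5).
  Immediate.

  (4) $\Longrightarrow$ (1) and (5) $\Longrightarrow$ (1).
  By Theorem~\ref{thm:NonAmenable}.

  (6) $\Longrightarrow$ (5).
  By Corollary~\ref{cor:Undecidable}.

  (1) $\Longrightarrow$ (6).
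  The theory $\FPMP_\Gamma$ is complete in continuous logic \cite{Gir}.
  It is recursively axiomatised, since freeness says that for each $\gamma \neq 1$ there is a partition into three sets, each disjoint from its image under $\gamma$.
  It is therefore decidable, by the completeness theorem \cite{BP}.
\end{proof}

\begin{cor}
  Assume that the Continuum Hypothesis fails.
  Then a countably infinite group $\Gamma$ is amenable if and only if, for each ergodic $\Gamma$-system $X$, the ultrapowers of $M_X$ along non-principal ultrafilters on $\bN$ are all isomorphic.
\end{cor}
\begin{proof}
  By Farah--Hart--Sherman \cite{FHS}, when the Continuum Hypothesis fails, a separable structure in a countable language has a unique such ultrapower if and only if its theory is stable.
\end{proof}

\begin{rmk}
  The action of the free group of rank two on its profinite completion is stable and existentially closed \cite{BHI}, and in particular weakly equivalent to all its extensions.
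  By Theorem~\ref{thm:Extension}, one of these extensions is unstable.
  Stability is therefore not an invariant of weak equivalence.
\end{rmk}

\section{A group with no stable free system}
\label{sec:Monster}

So far we have chosen the system to suit the group.
We now place the independence property in the Cayley graph itself, so that every free system inherits it.

\begin{fct}
  \label{fct:Graphs}
  \begin{enumerate}
  \item \textup{(Margulis \cite{Mar}, Bourgain--Gamburd \cite{BG})}
    Consider finitely many matrices, at least two, that freely generate a subgroup of $\SL_2(\bZ)$.
    For large primes $q$, the corresponding Cayley graphs of $\SL_2(\bF_q)$ form an expander family, and have girth at least $c \log q$ for some $c > 0$.
  \item \textup{(Osajda \cite{Osa})}
    Let $(\Theta_m)$ be finite connected graphs of uniformly bounded degree, with girth tending to infinity, and with bounded ratio of diameter to girth.
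    Then there is a finitely generated group into whose Cayley graph infinitely many of the $\Theta_m$ embed isometrically.
  \item \textup{(Ab\'ert--Weiss \cite{AW})}
    A free system of an infinite group weakly contains the Bernoulli shifts.
    In particular, given $p \in (0,1)$ and finitely many $\gamma \neq 1$, it contains sets $A$ with $\mu(A)$ arbitrarily close to $p$ and each $\mu(A \cap \gamma A)$ arbitrarily close to $p^2$.
  \end{enumerate}
\end{fct}

Finite sets are equipped with the uniform probability.

\begin{lem}
  \label{lem:Gadget}
  There is a constant $K$ with the following property.
  For every $m \geq 1$, letting $I = \{1,\dots,m\}$, there exist a finite set $V$, permutations $\sigma_1,\dots,\sigma_5$ of $V$, and functions $a_i, b_J \colon V \to \bF_2$ for $i \in I$ and $J \subseteq I$, such that the minimum over $f,g \colon V \to \bF_2$ of
  \begin{gather}
    \label{eq:Gadget}
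    \bP(f + g \neq a_i b_J) + K \sum_{h=1,2} \bP(f \circ \sigma_h \neq f) + K \sum_{h=3,4} \bP(g \circ \sigma_h \neq g)
  \end{gather}
  is zero if $i \in J$, and at least $1/4$ otherwise.
  Moreover, the Schreier graphs $\Theta_m$ of these permutations satisfy the hypotheses of Fact~\ref{fct:Graphs}(2).
\end{lem}
\begin{proof}
  Let $g_1,\dots,g_5$ freely generate a subgroup of $\SL_2(\bZ)$, and let $G = \SL_2(\bF_q)$.
  By Fact~\ref{fct:Graphs}(1) there is $K$ such that, for large $q$, every $f \colon G \to \bF_2$ is constant outside a set of probability at most $K \sum_{h=1,2} \bP\bigl(f(g_h w) \neq f(w)\bigr)$, and similarly for $h = 3,4$.

  Choose a large prime $q \equiv 1 \pmod{2^{m + 2^m}}$.
  Since $q - 1$ divides $|G|$, there are independent uniform functions $a_i, b_J \colon G \to \bF_2$.
  Let $E = \{(i,J) : i \in J\}$, and define $c \colon G \to \bF_2^E$ by $c_{(i,J)} = a_i b_J$.
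  Let $V = G \times \bF_2^E$, let $\zeta$ be a cyclic permutation of the whole of $\bF_2^E$, and set
  \begin{gather*}
    \sigma_h(w,u) =
    \begin{cases}
      (g_h w, \ u) & h = 1,2, \\
      \bigl(g_h w, \ u + c(w) + c(g_h w)\bigr) & h = 3,4, \\
      (g_h w, \ \zeta u) & h = 5.
    \end{cases}
  \end{gather*}
  The Schreier graph covers the Cayley graph of $G$, so its girth is at least a constant multiple of $\log q$.
  Using first $\sigma_5$ and then $\sigma_1,\sigma_2$, its diameter is at most $2^{|E|} + O(\log q)$, where the implicit constant does not depend on $m$.
  The last assertion follows if $q$ is large enough in terms of $m$.

  If $i \in J$, then $f = u_{(i,J)}$ and $g = u_{(i,J)} + a_i b_J$ make \eqref{eq:Gadget} vanish.
  Assume that $i \notin J$.
  The orbits of $\sigma_1,\sigma_2$ are the level sets of $u$, those of $\sigma_3,\sigma_4$ are the level sets of $u + c(w)$, and each is a copy of $G$.
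  By the choice of $K$, it is enough to prove that $\bP(f + g \neq a_i b_J) \geq 1/4$ when $(-1)^f = \phi(u)$ and $(-1)^g = \psi(u + c(w))$ for some functions $\phi$ and $\psi$.
  Expanding them in characters of $\bF_2^E$ and averaging over $u$,
  \begin{gather*}
    \bE \, (-1)^{f + g + a_i b_J} = \sum_{\chi \in \bF_2^E} \hat\phi(\chi) \hat\psi(\chi) \, \bE \, (-1)^{\chi \cdot c + a_i b_J}.
  \end{gather*}
  Since $(i,J) \notin E$, each $\chi \cdot c + a_i b_J$ is a bilinear form in $(a,b)$ of some rank $\ell \geq 1$, and the last expectation equals $2^{-\ell} \leq 1/2$.
  By Cauchy--Schwarz the sum is at most $1/2$, as required.
\end{proof}

\begin{thm}
  \label{thm:Monster}
  There exist an infinite, finitely generated group $\Gamma$ and an affine formula that has the independence property in every free $\Gamma$-system.
  In particular, the Bernoulli shifts of $\Gamma$ and its existentially closed systems are unstable.
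\end{thm}
\begin{proof}
  Apply Fact~\ref{fct:Graphs}(2) to the graphs of Lemma~\ref{lem:Gadget}.
  We obtain a group $\Gamma$ with a finite symmetric generating set $\Sigma$ and, for infinitely many $m$, an injection $\iota \colon V \to \Gamma$ such that $\iota(\sigma_h v) \in \Sigma \, \iota(v)$ for all $h$ and $v$.
  Consider the affine formula
  \begin{multline*}
    \varphi\bigl(y; y', C, (C_{h,\gamma})\bigr) = \inf_{f,g} \Bigl[ \mu\bigl(C \cap (f \mathbin{\triangle} g \mathbin{\triangle} (y \cap y'))\bigr) \\
    + K \sum_{\substack{h=1,2 \\ \gamma \in \Sigma}} \mu\bigl(C_{h,\gamma} \cap (f \mathbin{\triangle} \gamma^{-1} f)\bigr)
    + K \sum_{\substack{h=3,4 \\ \gamma \in \Sigma}} \mu\bigl(C_{h,\gamma} \cap (g \mathbin{\triangle} \gamma^{-1} g)\bigr) \Bigr].
  \end{multline*}
  Fix $\varepsilon > 0$ such that $(2 + 16K)\varepsilon \leq 1/8$.
  Let $X$ be a free $\Gamma$-system, and let $m$ be as above.
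  By Fact~\ref{fct:Graphs}(3), there is $A \subseteq X$ such that
  \begin{gather*}
    \varepsilon/2 \leq |V| \mu(A) \leq \varepsilon,
    \qquad
    \mu\bigl(\iota(v) A \cap \iota(v') A\bigr) \leq 2\mu(A)^2 \quad \text{for } v \neq v'.
  \end{gather*}
  Equip $A \times V$ with the normalised product measure, and let $p(x,v) = \iota(v) x$.
  The set $\Omega \subseteq A \times V$ of points that share their image under $p$ with no other point has measure at least $1 - 2\varepsilon$.
  On $\Omega$, the map $p$ is injective and multiplies measures by $|V| \mu(A)$.
  Define
  \begin{gather*}
    C = p(\Omega), \qquad y_i = p\bigl(\Omega \cap \{a_i = 1\}\bigr), \qquad y'_J = p\bigl(\Omega \cap \{b_J = 1\}\bigr), \\
    C_{h,\gamma} = p\bigl\{ (x,v) \in \Omega : (x,\sigma_h v) \in \Omega \text{ and } \iota(\sigma_h v) = \gamma \iota(v) \bigr\}.
  \end{gather*}

  If $i \in J$, transport to $C$ a pair of functions at which \eqref{eq:Gadget} vanishes.
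  This shows that $\varphi$ vanishes at $\bigl(y_i; y'_J, C, (C_{h,\gamma})\bigr)$.

  If $i \notin J$, pull back arbitrary sets $f,g \subseteq X$ along $p$.
  On each copy $\{x\} \times V$ the quantity \eqref{eq:Gadget} is at least $1/4$, and hence so is its average over $x$.
  Now discard from its first term the points outside $\Omega$, and from the term of each $\sigma_h$ the points $(x,v)$ for which $(x,v)$ or $(x,\sigma_h v)$ lies outside $\Omega$.
  This costs at most $2\varepsilon + 16K\varepsilon \leq 1/8$.
  What remains, multiplied by $|V| \mu(A)$, is the expression in brackets in $\varphi$.
  The value of $\varphi$ is therefore at least $\varepsilon/16$.
  This bound does not depend on $m$, which completes the proof.
\end{proof}

Our methods do not apply to the Bernoulli shifts of more familiar groups.

\begin{qst}
  Is the Bernoulli shift of the free group of rank two stable?
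  Is its theory decidable?
\end{qst}

\end{document}
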